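\documentclass[12pt]{article}
\title{Finite quotients of division rings: infinitesimals and valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem-star}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Dd}{\mathbb{D}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\maketitle

\begin{abstract}
  We prove that a finite quotient of the multiplicative group of a
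  finite-dimensional division algebra is, modulo its center, a
  congruence quotient for finitely many valuations.  This answers a
  question of Rapinchuk, Segev and Seitz, over an arbitrary ground
  field.  We also answer the more general question of Efrat, Rapinchuk
  and Segev on V-graphs of diameter three.  Both results come from a
  local-global principle for three-term linear equations, valid in
  every infinite division ring.  As an application, we show without the
  classification of finite simple groups that the finite quotients are
  solvable, and we bound their Fitting length in terms of the degree.
\end{abstract}

\section{Introduction}
Let $D$ be a division algebra of finite dimension over an infinite
center $K$, and let $N$ be a normal subgroup of finite index in
$D^\times$.  Two questions ask when $N$ has to be a congruence subgroup:
\begin{itemize}
\item The \emph{commuting graph question} of Rapinchuk, Segev and Seitz
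  (\cite{RSS}, Question~1).  Suppose that $K$ is finitely generated and
  the commuting graph of $D^\times/N$ has diameter at least 3.  Is $N$
  open with respect to finitely many height one valuations of $D$?
\item The \emph{V-graph question} of Efrat, Rapinchuk and Segev
  (\cite{ERS}, Question~2).  Suppose that $D$ is commutative or $K$ is
  finitely generated, that $-1 \in N$, and that $D^\times/N$ supports a
  V-graph of diameter at least 3.  Is $N$ open with respect to a
  non-empty finite set of valuations of $D$?
\end{itemize}
The vertices of these graphs are the non-identity elements of
$D^\times/N$.  In the commuting graph, two vertices are adjacent when
they commute.  V-graphs generalize commuting graphs, and we need only
the first of their axioms:
\begin{equation}
  \text{if $a, b \in D^\times \setminus N$ and $a - b \in N$, then $aN$
  and $bN$ are equal or adjacent.} \tag{V1}
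\end{equation}

The subject began with the proof by Segev and Seitz \cite{Segev, SS} of
the Margulis--Platonov conjecture for inner forms of type $A$.  For
finitely generated $K$, Rapinchuk and Segev \cite{RS} obtained a
valuation from a commuting graph of diameter at least 4.  In \cite{RSS}
the hypothesis was weakened to a condition lying between diameter 3 and
diameter 4.  V-graphs of diameter at least 4 are treated in \cite{ERS},
along with partial results on several valuations.  At diameter 3, one
valuation is known not to suffice.

We answer both questions positively, with no hypothesis on $K$.  For the
commuting graph, all that matters is that the quotient has trivial
center.
\begin{theorem-star}[Theorems~\ref{congruence} and \ref{v-graph}]
  Let $D$ and $N$ be as in the first sentence above.
  \begin{enumerate}
  \item The preimage in $D^\times$ of the center of $D^\times/N$ is open
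    with respect to finitely many valuations of $D$.
  \item If $-1 \in N$ and $D^\times/N$ supports a V-graph of diameter at
    least 3, then $N$ is open with respect to a non-empty finite set of
    valuations of $D$.
  \end{enumerate}
  If $K$ has finite transcendence degree over its prime field, the
  valuations can be taken of height one.
\end{theorem-star}
The center cannot be left out of (1).  Already $\mathbb{Q}^\times$ has
uncountably many subgroups of index 2, of which only countably many are
open.

The main theorem of \cite{RSS} says that $D^\times/N$ is solvable.  Its
proof depends on the classification of finite simple groups.  We remove
this dependence and obtain a bound.
\begin{theorem-star}[Theorem~\ref{fitting}]
  If $[D:K] = n^2$, then $D^\times/N$ is solvable of Fitting length at
  most $\Omega(n) + 2$, where $\Omega(n)$ counts the prime factors of
  $n$ with multiplicity.
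\end{theorem-star}

Behind these results is a local-global principle that needs no
assumption on the dimension.
\begin{theorem-star}[Theorem~\ref{local-global}]
  Let $D$ be any infinite division ring and $N$ a normal subgroup of
  finite index in $D^\times$.  There is a normal subgroup $N^\sharp
  \supseteq N$, open with respect to finitely many V-topologies on $D$,
  such that an equation
  \[ ax + by + cz = 0 \qquad (a,b,c \in D^\times) \]
  can be solved in $N$ whenever it can be solved in $N^\sharp$.
\end{theorem-star}

Our method is the one Johnson \cite{J1} uses to find valuations on
dp-finite fields.  It has three stages:
\begin{enumerate}
\item Define a group of infinitesimals in a saturated extension.
\item Show that its ring of multipliers is semilocal, with valuation
  rings as localizations.
\item Bring the valuations back to $D$.
\end{enumerate}
The structure $(D,N)$ need not be tame in any model-theoretic sense, so
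we must do without dp-rank.

\subsection{Choosing the infinitesimals}
Call $\varepsilon$ infinitesimal if $a + \varepsilon$ and $a$ lie in the
same coset of $N$ for every $a \in D^\times$.  Sets of this kind appear
in Segev's work \cite{Segev}, and for fields in \cite{DHK}.  Non-zero
infinitesimals exist by the Ramsey-theoretic arguments with which
Bergelson and Shapiro \cite{BS} and Turnwald \cite{Turnwald} proved that
$N - N = D$.  There is no evident reason for them to form a group.  We
therefore first enlarge $N$ to the group $N^\sharp$ of elements that
three-term equations cannot tell apart from 1.  After this change,
closure under addition takes one line.

\subsection{The ring of multipliers}
The central observation of \cite{J1}, \S10.3--10.4, is that a subring
$R$ of a field is a finite intersection of valuation rings if there are
finitely many constants $q$ such that, for every $b$, some $(b-q)^{-1}$
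lies in $R$.  Johnson gets such a ring from the multipliers of
type-definable groups, using a rank bound.  We get the same property for
the multipliers of the infinitesimals by combining the Hales--Jewett
theorem with the identity
\[ b - c = c(b-1) + (1-c)b. \]
This is Proposition~\ref{key}.  Since $D$ is not commutative, the
resulting semilocal ring could have matrix rings as residue rings.  We
exclude them by another appeal to the definition of $N^\sharp$.

\begin{remark}
  Additive recurrence for the coloring given by a finite quotient is
  also used in the recent preprints \cite{OpenAI} on the remaining cases
  of the Margulis--Platonov conjecture.  Those papers concern global
  fields and take the case of inner forms as an input.  For that case,
  Rapinchuk \cite{Rap} had reduced the use of the classification to the
  two-generation of finite simple groups.
\end{remark}

\subsection{Returning to \texorpdfstring{$D$}{D}}
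The valuation rings we construct are trivial on $D$, but they are
$\vee$-definable, and so they induce V-topologies on $D$.  This passage
follows Prestel and Ziegler \cite{PZ} and Johnson \cite{J2}.  In finite
dimension, V-topologies come from valuations or absolute values.  In
infinite dimension we obtain only the topologies; see
Question~\ref{open}.

\subsection{Outline}
In \S\ref{sec:equations} we define $N^\sharp$ and recall the Ramsey
theory we need.  Section~\ref{sec:inf} introduces the infinitesimals and
their multipliers.  In \S\ref{sec:rings} we construct the valuation rings
and prove the local-global principle.  Section~\ref{sec:fd} describes
V-topologies on finite-dimensional algebras.  In \S\ref{sec:end} we
answer the two questions and bound the Fitting length.

\section{Three-term equations} \label{sec:equations}
Let $D$ be an infinite division ring, possibly commutative, and let $N$
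be a normal subgroup of finite index in $D^\times$.  Write $A =
D^\times/N$, and let $\chi : D^\times \to A$ be the quotient map.  We put
$\chi(0) = 0$, a symbol outside $A$.

A \emph{valuation} on $D$ is a non-trivial homomorphism from $D^\times$
to an ordered abelian group that satisfies the ultrametric inequality.
It has \emph{height one} if it is real-valued.  A \emph{V-topology} is a
non-discrete Hausdorff ring topology in which, for each neighborhood $W$
of 0, there is a neighborhood $W'$ of 0 such that
\[ xy \in W' \implies x \in W \text{ or } y \in W. \]
A subgroup of $D^\times$ is \emph{open with respect to} $\tau_1, \ldots,
\tau_r$ if it contains $D^\times \cap (1 + W_1) \cap \cdots \cap (1+W_r)$
for some $\tau_i$-neighborhoods $W_i$ of 0.  We allow $r = 0$, in which
case the subgroup is $D^\times$.

\begin{definition}
  Let $E \subseteq A^3$ be the set of triples $(\chi(a),\chi(b),\chi(c))$
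  with $a,b,c \in D^\times$ and $a + b + c = 0$.  Put
  \[ A_0 = \{s \in A ~|~ (s\alpha,\beta,\gamma) \in E \text{ for all }
  (\alpha,\beta,\gamma) \in E\}, \qquad N^\sharp = \chi^{-1}(A_0). \]
  We say that $N$ is \emph{reduced} if $N^\sharp = N$.
\end{definition}

\begin{lemma} \label{sharp}
  The set $N^\sharp$ is a reduced normal subgroup containing $N$.  If
  $a,b,c \in D^\times$ and $ax + by + cz = 0$ has a solution in
  $N^\sharp$, then it has a solution in $N$.
\end{lemma}
\begin{proof}
  The set $A_0$ contains 1 and is closed under products, so it is a
  subgroup of the finite group $A$.  It is normal because $E$ is
  invariant under simultaneous conjugation.  Since $E$ is invariant under
  permutations of the coordinates, it is a union of cosets of $A_0^3$.
  This is the assertion about equations.  It also says that $E$ is the
  full preimage of the corresponding subset of $(A/A_0)^3$.  If $sA_0$
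  preserves that subset, then $s$ preserves $E$, so $s \in A_0$.  Thus
  $N^\sharp$ is reduced.
\end{proof}

Fix a finite set $C \subseteq D \setminus \{0,1\}$ on which the pair
$(\chi(c),\chi(1-c))$ takes all the values that it takes on $D \setminus
\{0,1\}$.

\begin{lemma} \label{test}
  Let $N$ be reduced and $s \in A$.  Suppose that for each $c \in C$
  there are $y, z \in D$ with
  \[ \chi(y) = \chi(c), \qquad \chi(z) = \chi(1-c), \qquad
  \chi(y+z) = s. \]
  Then $s = 1$.
\end{lemma}
\begin{proof}
  By the choice of $C$, such $y, z$ exist for every $c \ne 0,1$.  Let
  $a_1 + a_2 + a_3 = 0$ with $a_i \in D^\times$.  Take $c = -a_2
  a_1^{-1}$, so that $1 - c = -a_3 a_1^{-1}$.  The elements $(y+z)a_1$,
  $-ya_1$, $-za_1$ have sum zero, and they show that
  $(s\chi(a_1),\chi(a_2),\chi(a_3)) \in E$.  So $s \in A_0 = 1$.
\end{proof}

The next two statements are known; compare \cite{BS, Turnwald}.

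\begin{lemma} \label{gallai}
  Let $F \subseteq D$ be finite and $k \ge 1$.  There is a finite $Q
  \subseteq D$ such that every $k$-coloring of $Q$ has a monochromatic
  subset of the form $q + F\lambda$, with $q \in D$ and $\lambda \in
  D^\times$.
\end{lemma}
\begin{proof}
  By the Hales--Jewett theorem \cite{HJ}, there is $m$ such that every
  $k$-coloring of $F^m$ has a monochromatic combinatorial line.  As $D$
  is infinite, we can choose $\lambda_1, \ldots, \lambda_m \in D$ with
  all non-empty subsums non-zero.  Let $Q$ be the image of $F^m$ under
  $(f_i) \mapsto \sum f_i \lambda_i$.  This map takes each combinatorial
  line to a set of the required form.
\end{proof}

\begin{corollary} \label{recurrence}
  For every finite $F \subseteq D^\times$ there are infinitely many $x
  \in D$ such that $\chi(a+x) = \chi(a)$ for all $a \in F$.  Moreover, $N
  - N = D$.
\end{corollary}
\begin{proof}
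  We may assume $F \ne \emptyset$.  Color $D$ by $\chi$ and take a
  monochromatic set $q + (F^{-1} \cup \{0\})\lambda$.  It has at least
  two elements, so its color is not 0.  Then $x = \lambda q^{-1}$ is
  non-zero and $\chi(1 + a^{-1}x) = 1$ for $a \in F$, as required.  Any
  non-zero solution $x$ is excluded by adding $-x$ to $F$, so there are
  infinitely many.  If $F$ meets every coset of $N$, then so does the set
  of elements $a^{-1}x = (1 + a^{-1}x) - 1 \in N - N$.  Since $N - N$ is
  stable under multiplication by $N$, it equals $D$.
\end{proof}

\section{Infinitesimals} \label{sec:inf}
\emph{Until the statement of Theorem~\ref{local-global}, assume that $N$
is reduced and $N \ne D^\times$.}

Let $\Dd$ be a monster elementary extension of $(D,+,\cdot,N)$, with $D$
small.  A set is \emph{type-definable} if it is a small intersection of
definable sets, and \emph{$\vee$-definable} if it is a small union of
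definable sets.  The map $\chi$ extends to a $D$-definable homomorphism
$\Dd^\times \to A$.  By elementarity, Lemma~\ref{test} remains true when
$y, z$ are taken in $\Dd$.

\subsection{The group of infinitesimals}
\begin{definition}
  For finite $F \subseteq D^\times$, let
  \[ U_F = \{x \in \Dd ~|~ \chi(a + x) = \chi(a) \text{ for all } a \in
  F\}. \]
  The set of \emph{infinitesimals} is $I = \bigcap_F U_F$.
\end{definition}
Equivalently, $\varepsilon \in I$ if and only if $\chi(1 + a\varepsilon)
= 1$ for all $a \in D$.

\begin{lemma} \label{group}
  The set $I$ is a non-zero additive group, $DID \subseteq I$, and $I
  \cap D = 0$.
\end{lemma}
\begin{proof}
  We have $I \ne 0$ by Corollary~\ref{recurrence} and saturation.  It is
  clear that $I \cap D = 0$.  For $a, b, c \in D^\times$ and $\varepsilon
  \in I$,
  \[ \chi(a + b\varepsilon c) = \chi(b)\chi(b^{-1}ac^{-1} +
  \varepsilon)\chi(c) = \chi(a), \]
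  so $b\varepsilon c \in I$.  It remains to show that $\chi(1 +
  \varepsilon + \delta) = 1$ for $\varepsilon, \delta \in I$.  For every
  $c \in D \setminus \{0,1\}$ we have
  \[ 1 + \varepsilon + \delta = (c + \varepsilon) + (1 - c + \delta), \]
  and the summands have images $\chi(c)$ and $\chi(1-c)$.  If the left
  side is non-zero, Lemma~\ref{test} applies.  If it is zero, then
  $\chi(c) = \chi(c-1)$, so $1 - c^{-1} \in N$ for all such $c$.  This
  gives $N = D^\times$, which we excluded.
\end{proof}

\subsection{Multipliers}
\begin{definition}
  Let $R$ be the set of $y \in \Dd$ such that $\chi(1 + y\varepsilon) =
  1$ for all $\varepsilon \in I$.  For finite $F \subseteq D^\times$, let
  $B_F$ be the set of $y \in \Dd$ such that $\chi(1 + yx) = 1$ for all $x
  \in U_F$.
\end{definition}
By saturation, $R$ is the directed union of the $D$-definable sets $B_F$.

\begin{lemma}
  We have $R = \{y ~|~ yI \subseteq I\} = \{y ~|~ Iy \subseteq I\}$.  In
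  particular, $R$ is a subring of $\Dd$ containing $D$.
\end{lemma}
\begin{proof}
  If $yI \subseteq I$ then $y \in R$.  Conversely, for $y \in R$,
  $\varepsilon \in I$ and $a \in D^\times$,
  \[ \chi(a + y\varepsilon) = \chi(1 + y\varepsilon a^{-1})\chi(a) =
  \chi(a). \]
  The elements $1 + y\varepsilon$ and $1 + \varepsilon y$ are conjugate,
  so the definition of $R$ is left-right symmetric.  This gives the
  second equality.
\end{proof}

The following proposition takes the place of the mutation argument in
\cite{J1}, \S10.3.

\begin{proposition} \label{key}
  There is a finite set $Q \subseteq D$ such that for every $b \in \Dd$,
  some $q \in Q$ satisfies $b \ne q$ and $(b - q)^{-1} \in R$.
\end{proposition}
\begin{proof}
  Let $F = C \cup \{0,1\}$, and take $Q$ from Lemma~\ref{gallai} for
  $(|A|+1)^2$ colors.  Suppose the conclusion fails for $b$.  Then for
  each $q \in Q$ there is $\varepsilon_q \in I$ with
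  \[ \chi(b - q - \varepsilon_q) \ne \chi(b - q). \]
  Indeed, for $b \ne q$ this restates $(b-q)^{-1} \notin R$, and for $b =
  q$ any non-zero infinitesimal will do.  Color $q$ by the pair
  $(\chi(b-q), \chi(b - q - \varepsilon_q))$, and let $q_0 + F\lambda$ be
  monochromatic.  Replace $b$ by $(b - q_0)\lambda^{-1}$ and put
  $\delta_f = \varepsilon_{q_0 + f\lambda}\lambda^{-1} \in I$.  We now
  have distinct $u, u' \in A \cup \{0\}$ such that
  \[ \chi(b - f) = u, \qquad \chi(b - f - \delta_f) = u' \qquad \text{for
  all } f \in F. \]
  Neither $u$ nor $u'$ is 0, since $b$ cannot be congruent to both 0 and
  1 modulo $I$.

  Given $c \in C$, put $c' = c + \delta_c$ and
  \[ y = c'(b-1)b^{-1}, \qquad z = 1 - c'. \]
  As $\chi(b-1) = \chi(b)$ and $\delta_c \in I$, we have $\chi(y) =
  \chi(c)$ and $\chi(z) = \chi(1-c)$.  On the other hand,
  \[ y + z = \bigl(c'(b-1) + (1-c')b\bigr)b^{-1} = (b - c')b^{-1}, \]
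  so $\chi(y+z) = u'u^{-1}$, independently of $c$.  Lemma~\ref{test}
  gives $u' = u$, a contradiction.
\end{proof}

Applying the proposition to $b = x^{-1}$, we see that
\begin{equation} \label{w-eq}
  \text{for every $x \in \Dd^\times$ there are $q \in Q$ and $0 \ne w \in
  R$ with } w = x(1 + qw).
\end{equation}

\begin{corollary} \label{ideal}
  The group $I$ is a two-sided ideal of $R$, contained in the Jacobson
  radical.
\end{corollary}
\begin{proof}
  Let $0 \ne \varepsilon \in I$, and write $w = \varepsilon(1 + qw)$ as
  in (\ref{w-eq}).  Then $w \in IR \subseteq I$.  For $\delta \in I$, both
  $qw$ and $qw + \delta w$ are infinitesimal, and
  \[ 1 + \delta\varepsilon = (1 + qw + \delta w)(1 + qw)^{-1}. \]
  So $\chi(1 + \delta\varepsilon) = 1$, and $\varepsilon \in R$.  Thus
  $I$ is an ideal.  Likewise the identity
  \[ 1 + (1+\varepsilon)^{-1}\delta = (1+\varepsilon)^{-1}(1 +
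  \varepsilon + \delta) \]
  shows that $(1 + \varepsilon)^{-1} \in R$.  Hence $1 + I \subseteq
  R^\times$.
\end{proof}

\section{Valuation rings} \label{sec:rings}
Let $J$ be the Jacobson radical of $R$.

\subsection{The Jacobson radical}
\begin{lemma}
  There are division rings $\Delta_1, \ldots, \Delta_r$ such that $R/J
  \cong \prod_{i=1}^r M_{n_i}(\Delta_i)$.
\end{lemma}
\begin{proof}
  Suppose that the left module $R$ maps onto a direct sum $\bigoplus_{q
  \in Q} L_q$ of simple modules.  Let $(\ell_q)$ be the image of 1, so
  that every $\ell_q$ is non-zero.  Choose $b \in R$ with image
  $(q\ell_q)$.  Then $(b-q)\ell_q = 0$ for all $q$, so no $b - q$ is a
  unit of $R$.  This contradicts Proposition~\ref{key}.

  Consequently, if $L$ is a finite intersection of maximal left ideals,
  the semisimple module $R/L$ has length less than $|Q|$.  An $L$ for
  which this length is largest must equal $J$.  So $R/J$ is semisimple,
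  and the Wedderburn--Artin theorem applies.
\end{proof}

For $x \in R$, write $x_i$ for its image in $M_{n_i}(\Delta_i)$.  Let
$\MM_i$ be the kernel of $x \mapsto x_i$, and let $S_i = R \setminus
\MM_i$.  Choose $e_i \in R$ with $i$th component 1 and all other
components 0.

\begin{proposition} \label{radical}
  ~
  \begin{enumerate}
  \item Each $S_i$ is $\vee$-definable.
  \item An element $x \in \Dd$ lies outside $J$ if and only if $xR$ meets
    some $S_i$.
  \item $I = J$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  \begin{enumerate}
  \item The ring $R/\MM_i$ is simple.  So an element $w \in R$ lies in
    $S_i$ if and only if the two-sided ideal generated by $w$ and $1 -
    e_i$ contains 1.  This condition is $\vee$-definable because $R$ is.
  \item If $x \in J$ then $xR \subseteq J$.  If $x \notin J$, take $w =
    x(1 + qw)$ as in (\ref{w-eq}).  Were $w$ in $J$, the element $1 + qw$
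    would be a unit and $x$ would be in $J$.  So $w \in R \setminus J =
    \bigcup_i S_i$.
  \item By the first two parts, $J$ is type-definable.  It is contained
    in the directed union of the $B_F$, and hence in a single $B_F$.  By
    Corollary~\ref{recurrence}, choose $d \in U_F \cap D^\times$.  If $y
    \in J$, then $yd^{-1} \in J \subseteq B_F$, and so $\chi(1 + y) = 1$.
    As $DJ \subseteq J$, this gives $J \subseteq I$.  The other inclusion
    is Corollary~\ref{ideal}. \qedhere
  \end{enumerate}
\end{proof}

\subsection{Excluding matrix rings}
Since $\chi$ is trivial on $1 + J$, its restriction to $R^\times$ factors
through $(R/J)^\times$.  Thus there are homomorphisms $\psi_i :
GL_{n_i}(\Delta_i) \to A$ such that
\[ \chi(x) = \psi_1(x_1) \cdots \psi_r(x_r) \qquad \text{for } x \in
R^\times. \]

\begin{lemma} \label{nontrivial}
  Every $\psi_i$ is non-trivial.
\end{lemma}
\begin{proof}
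  Suppose $\psi_i$ is trivial, and write $e = e_i$.  If $a \in D$ and $a
  \ne -1$, then $1 + ae$ is a unit of $R$ whose components other than the
  $i$th are 1.  Therefore
  \begin{equation} \label{almost}
    \chi(1 + ae) = 1 \qquad \text{for all } a \in D \setminus \{-1\}.
  \end{equation}
  Since $I \subseteq R$, compactness gives a finite $F$ with $U_F
  \subseteq B_F$.  By Corollary~\ref{recurrence}, choose $d \in U_F \cap
  D^\times$ with $d^{-1} \notin F$.  For $a \in F$ we have $a^{-1}d^{-1}
  \ne 1$, so (\ref{almost}) gives $\chi(a - d^{-1}e) = \chi(a)$.  Hence
  $-d^{-1}e \in U_F \subseteq B_F$, and so $\chi(1 - d^{-1}ed) = 1$.
  Conjugating, we find that (\ref{almost}) also holds for $a = -1$.  But
  then $e \in I = J$, which is false.
\end{proof}

\begin{proposition}
  Every $n_i$ equals 1.
\end{proposition}
\begin{proof}
  Suppose $m = n_i \ge 2$, and write $\Delta = \Delta_i$, $\psi =
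  \psi_i$.  The ring $\Delta$ is infinite, because $D$ embeds in
  $M_m(\Delta)$.  So $\ker \psi$ contains a non-identity elementary
  transvection.  These are all conjugate in $GL_m(\Delta)$, and they
  generate the kernel of the Dieudonn\'e determinant.  Thus $\psi$
  factors through that determinant.

  Fix $\mu \in \Delta \setminus \{0,1\}$ and consider the matrices
  \[ Y = \begin{pmatrix} 0 & f \\ 1 & g \end{pmatrix} \oplus \mu 1_{m-2}
  \qquad (f, g \in \Delta). \]
  The determinants of $Y$ and $1 - Y$ are represented by $-f\mu^{m-2}$
  and $(1 - f - g)(1-\mu)^{m-2}$.  So $\psi(Y)$ and $\psi(1-Y)$ can be
  prescribed independently in the image of $\psi$.

  Let $X \in GL_m(\Delta)$ and $c \in C$.  Choose $Y$, with $Y$ and $1-Y$
  invertible, so that
  \[ \psi(YX) = \psi(c_i), \qquad \psi((1-Y)X) = \psi(1 - c_i). \]
  Take $y, z \in R$ whose $i$th components are $YX$ and $(1-Y)X$, and
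  whose other components are those of $c$ and $1-c$, respectively.  Then
  $y$, $z$ and $y+z$ are units, and their images under $\chi$ are
  $\chi(c)$, $\chi(1-c)$ and $\psi(X)$.  By Lemma~\ref{test}, $\psi(X) =
  1$.  As $X$ was arbitrary, this contradicts Lemma~\ref{nontrivial}.
\end{proof}

\subsection{From valuation rings to topologies}
We now have $R/I \cong \Delta_1 \times \cdots \times \Delta_r$, and each
$S_i$ is closed under multiplication.  Inside $\Dd$, put
\[ \Oo_i = \{as^{-1} ~|~ a \in R,~ s \in S_i\}, \qquad
   \mm_i = \{as^{-1} ~|~ a \in \MM_i,~ s \in S_i\}. \]

\begin{lemma} \label{localize}
  ~
  \begin{enumerate}
  \item $\Oo_i$ is a subring of $\Dd$, and $\mm_i$ is a proper two-sided
    ideal of $\Oo_i$.
  \item For $x \in \Dd^\times$, we have $x \in \mm_i$ if and only if
    $x^{-1} \notin \Oo_i$.
  \item $I = \mm_1 \cap \cdots \cap \mm_r$.
  \item $\mm_i$ is type-definable over $D$.
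  \end{enumerate}
\end{lemma}
\begin{proof}
  \begin{enumerate}
  \item Let $a \in R$ and $s \in S_i$.  Proposition~\ref{key} gives $w =
    (s^{-1}a - q)^{-1} \in R$, so that $aw = s(1 + qw)$.  If $w$ were in
    $\MM_i$, then $s$ would be too.  Thus $w \in S_i$, and $S_i$
    satisfies the right Ore condition.  So $\Oo_i$ is the localization of
    $R$ at $S_i$.  The map $R \to \Delta_i$ extends to $\Oo_i$, with
    kernel $\mm_i$.
  \item By (\ref{w-eq}), $x = w(1+qw)^{-1}$ with $w \in R$.  If $w \in
    \MM_i$ then $x \in \mm_i$, and if $w \in S_i$ then $x^{-1} \in
    \Oo_i$.  These conclusions exclude each other, as $1 \notin \mm_i$.
  \item Clearly $I \subseteq \mm_i$.  If $x \notin I$, then $xR$ meets
    some $S_i$ by Proposition~\ref{radical}, and so $x \notin \mm_i$.
  \item The ring $\Oo_i$ is $\vee$-definable because $R$ and $S_i$ are.
    By part 2, $\mm_i$ is type-definable.  So it is enough to show that
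    $\mm_i$ is invariant under each $\sigma \in \Aut(\Dd/D)$.  Such a
    $\sigma$ preserves $R$ and $I$.  Take a global coheir of the type of
    $e_i$ over $D$, and let $f_1, f_2, \ldots$ be a Morley sequence of it
    over $D \cup \{e_i, \sigma(e_i)\}$.  The sequences
    \[ e_i, f_1, f_2, \ldots \qquad \text{and} \qquad \sigma(e_i), f_1,
    f_2, \ldots \]
    are both $D$-indiscernible.  Their terms lie in $R$ and are
    idempotent modulo $I$, and $R/I$ has only finitely many idempotents.
    So in each sequence two terms are congruent modulo $I$, and therefore
    all terms are.  Hence $\sigma(e_i) \equiv e_i \pmod{I}$.  It follows
    that $\sigma$ preserves $\MM_i = \{x \in R ~|~ xe_i \in I\}$, and
    with it $\mm_i$. \qedhere
  \end{enumerate}
\end{proof}

We now drop the standing assumption on $N$.

\begin{theorem} \label{local-global}
  Let $D$ be an infinite division ring and $N$ a normal subgroup of
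  finite index in $D^\times$.  Then $N^\sharp$ is open with respect to
  finitely many V-topologies on $D$.  An equation $ax + by + cz = 0$ with
  $a,b,c \in D^\times$ is solvable in $N$ if and only if it is solvable
  in $N^\sharp$.
\end{theorem}
\begin{proof}
  The second assertion is part of Lemma~\ref{sharp}.  For the first, the
  same lemma lets us assume that $N$ is reduced.  We may also assume $N
  \ne D^\times$, so that the constructions above apply.  By
  Lemma~\ref{localize}, each $\mm = \mm_i$ satisfies
  \begin{gather*}
    \mm - \mm \subseteq \mm, \qquad \mm \cdot \mm \subseteq \mm, \qquad
    D \mm D \subseteq \mm, \qquad \mm \cap D = 0, \qquad \mm \ne 0, \\
    xy \in \mm \implies x \in \mm \text{ or } y \in \mm \qquad (x,y \in
    \Dd).
  \end{gather*}
  Consider the sets $W \cap D$, where $W \supseteq \mm_i$ is
  $D$-definable.  By compactness and elementarity, the displayed
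  properties say that these sets form a neighborhood basis at 0 for a
  V-topology $\tau_i$ on $D$.  Finally, $\chi$ equals 1 on $1 + \bigcap_i
  \mm_i$.  By compactness it equals 1 on $1 + \bigcap_i W_i$ for some
  $D$-definable $W_i \supseteq \mm_i$.
\end{proof}

\section{Finite-dimensional algebras} \label{sec:fd}
In this section $D$ has finite dimension over its center $K$.  We use the
following classical results.

\begin{fact} \label{classical}
  ~
  \begin{enumerate}
  \item (Kowalsky--D\"urbaum, Fleischer; see \cite{EP}, Appendix B.)  A
    V-topology on a field is induced by a valuation or an absolute value.
  \item (Stone; see \cite{PZ}, \S4.)  If $\tau_1, \ldots, \tau_r$ are
    distinct V-topologies on a field $K$, then the diagonal is dense in
    $\prod_i (K,\tau_i)$.
  \item (See \cite{TW}, Chapter 1, for the non-archimedean case.)  The
    absolute value of a complete field extends to any finite-dimensional
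    division algebra over it, and the extension induces the product
    topology.  In the archimedean case the algebra is $\mathbb{R}$,
    $\mathbb{C}$ or $\mathbb{H}$.
  \item (Ostrowski's theorem; see \cite{Morandi}.)  If $v$ is a valuation
    on $D$, with residue rings $\overline{D} \supseteq \overline{K}$,
    then $[\overline{D}:\overline{K}] \cdot [v(D^\times) : v(K^\times)]$
    divides $[D:K]$.
  \end{enumerate}
\end{fact}

\begin{lemma} \label{v-tops}
  A V-topology $\tau$ on $D$ is the product topology of a V-topology on
  $K$.  It is induced by a valuation or an archimedean absolute value on
  $D$.  If $K$ has finite transcendence degree over its prime field, the
  valuation can be taken of height one.
\end{lemma}
\begin{proof}
  Fix a $K$-basis of $D$, and write $x^{(j)}$ for the coordinates of $x$.
  Every $K$-linear map $D \to D$ has the form $x \mapsto \sum a_k x b_k$,
  so the coordinates are continuous.  Hence $\tau$ is the product
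  topology of $\tau|_K$.  In particular $\tau|_K$ is non-discrete, and so
  it is a V-topology.

  Suppose first that $\tau|_K$ comes from an absolute value, and let
  $\|x\| = \max_j |x^{(j)}|$.  After scaling by $K^\times$, the
  definition of V-topology gives a constant $\kappa > 0$ with $\|xy\| \ge
  \kappa \|x\| \|y\|$.  This inequality passes to the completion $D
  \otimes_K \widehat{K}$, which is therefore a division algebra.  Apply
  Fact~\ref{classical}.3.

  Otherwise $\tau|_K$ comes from a valuation $v$ with no coarsening of
  height one.  This cannot happen in finite transcendence degree.  Let
  $w(x) = \min_j v(x^{(j)})$.  By scaling again, there is $\gamma > 0$ in
  the value group such that
  \[ -\gamma \le w(xy) - w(x) - w(y) \le \gamma \qquad \text{for all }
  x,y \in D^\times. \]
  The lower bound comes from the structure constants, and the upper bound
  from the definition of V-topology.  The convex subgroup generated by
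  $\gamma$ is proper, by our assumption on $v$.  Modulo this subgroup,
  $w$ is a valuation on $D$ inducing $\tau$.
\end{proof}

\begin{lemma} \label{split}
  Suppose $N$ is open with respect to finitely many V-topologies.  Then
  it is open with respect to distinct V-topologies $\tau_1, \ldots,
  \tau_r$ for which
  \[ \chi(x) = \chi_1(x) \cdots \chi_r(x), \]
  where each $\chi_i : D^\times \to A$ is a non-trivial
  $\tau_i$-continuous homomorphism, and the images $A_i$ of the $\chi_i$
  centralize each other.  If $\tau_i$ is archimedean, then the
  corresponding completion of $D$ is $\mathbb{R}$, and $\chi_i(x)$
  depends only on the sign of $x$.
\end{lemma}
\begin{proof}
  By Lemma~\ref{v-tops} and Fact~\ref{classical}.2, the diagonal copy of
  $D^\times$ is dense in the topological group $\prod_i
  (D^\times,\tau_i)$.  As $A$ is finite and discrete, $\chi$ extends to a
  continuous homomorphism on this product.  Let $\chi_i$ be its
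  restriction to the $i$th factor, and discard the $\tau_i$ for which
  $\chi_i$ is trivial.  If $\tau_i$ is archimedean, then $\chi_i$ extends
  continuously to $\mathbb{R}^\times$, $\mathbb{C}^\times$ or
  $\mathbb{H}^\times$.  It is trivial on the identity component, and the
  last two groups are connected.
\end{proof}

\section{The congruence property and solvability} \label{sec:end}
\subsection{The two questions}
\begin{theorem} \label{congruence}
  Let $D$ be an infinite division ring, $N$ a normal subgroup of finite
  index in $D^\times$, and $Z$ the preimage of the center of
  $D^\times/N$.  Then $Z$ is open with respect to finitely many
  V-topologies.  If $D$ has finite dimension over its center $K$, these
  can be taken to come from valuations of $D$.  If $K$ also has finite
  transcendence degree over its prime field, the valuations can be taken
  of height one.
\end{theorem}
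\begin{proof}
  We show that $N^\sharp \subseteq Z$.  Let $t \in N^\sharp$ and $b \in D
  \setminus \{0,1\}$, and put $a = 1 - b$.  The equation
  \[ (ta)x + by - z = 0 \]
  has the solution $(a^{-1}t^{-1}a,1,1)$ in $N^\sharp$, so it has a
  solution $(x,y,z)$ in $N$.  The elements $taxz^{-1}$ and $byz^{-1}$ add
  up to 1, and therefore commute.  So $\chi(b)$ commutes with $\chi(ta)$.
  It also commutes with $\chi(a)$, and hence with $\chi(t)$.

  Theorem~\ref{local-global} now gives the first assertion.  In finite
  dimension, we may assume that $D$ is not commutative, since otherwise
  $Z = D^\times$.  Then Lemma~\ref{split}, applied to $Z$, leaves no
  archimedean topologies.  Conclude by Lemma~\ref{v-tops}.
\end{proof}

A group whose commuting graph has diameter at least 3 has trivial center.
So Theorem~\ref{congruence} answers the commuting graph question.

\begin{corollary} \label{one-valuation}
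  Let $D$ have finite dimension over its center $K$.  Suppose that $A$ is
  non-trivial, has trivial center, and is not a direct product of two
  non-trivial groups.  Then $N$ is open with respect to a single
  valuation.  It can be taken of height one if $K$ has finite
  transcendence degree over its prime field.
\end{corollary}
\begin{proof}
  By Theorem~\ref{congruence}, Lemma~\ref{split} applies to $N$.  We have
  $A = A_1 \cdots A_r$, and each $A_i \cap \prod_{j \ne i} A_j$ is
  central.  So the product is direct, and $r = 1$.  The topology $\tau_1$
  is not archimedean, because $D$ is not commutative.
\end{proof}

\begin{theorem} \label{v-graph}
  Let $D$ be an infinite division ring and $N$ a normal subgroup of
  finite index in $D^\times$ containing $-1$.  Suppose that some graph on
  $A \setminus \{1\}$ satisfies (V1) and has diameter at least 3.  Then
  $N$ is open with respect to a non-empty finite set of V-topologies.  If
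  $D$ has finite dimension over its center $K$, these can be taken to
  come from valuations of $D$.  If $K$ also has finite transcendence
  degree over its prime field, the valuations can be taken of height one.
\end{theorem}
\begin{proof}
  The hypothesis implies that $A \ne 1$ and that no vertex is within
  distance 1 of every vertex.

  Suppose $t \in N^\sharp \setminus N$, and let $b \in D^\times \setminus
  N$.  By Corollary~\ref{recurrence}, write $b = u - u'$ with $u, u' \in
  N$.  The equation $tx - by - z = 0$ has the solution $(t^{-1}u,1,u')$
  in $N^\sharp$, and so it has a solution in $N$.  By (V1), $\chi(t)$ is
  within distance 1 of $\chi(b)$.  As $b$ was arbitrary, this is
  impossible.  Therefore $N = N^\sharp$, and
  Theorem~\ref{local-global} gives the first assertion.

  Now let $D$ be finite-dimensional, and take $\tau_i, \chi_i, A_i$ as in
  Lemma~\ref{split}.  By Lemma~\ref{v-tops}, we only have to exclude
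  archimedean topologies.  Suppose $\tau_1$ is archimedean.  Then $D$ is
  a field and $A_1 = \{1,s\}$, where $s = \chi_1(-1) \ne 1$.  From
  $\chi(-1) = 1$ we get $s \in A_2 \cdots A_r$.  Thus any $g \in A$ can
  be written as $s g_2 \cdots g_r$ with $g_j \in A_j$.

  For $j \ge 2$, choose $y_j$ with $\chi_j(y_j) = g_j$.  Multiplying
  $y_j$ by the $|A|$th power of a $\tau_j$-small element, we can arrange
  that $\chi_j(1 + y_j) = 1$ as well.  Put $y_1 = -2$.  By
  Fact~\ref{classical}.2, take $y \in D$ sufficiently close to $y_j$ in
  $\tau_j$ for all $j$.  Then $\chi(y) = g$ and $\chi(1+y) = s$.  By
  (V1), the vertex $s$ is within distance 1 of every vertex $g$, a
  contradiction.
\end{proof}

This answers the V-graph question.

\subsection{The Fitting length}
For a finite group $G$, let $h(G)$ be the least length of a normal series
with nilpotent factors, and put $h(G) = \infty$ if $G$ is not solvable.
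For $H$ normal in $G$ we have $h(G) \le h(H) + h(G/H)$.  If $H$ lies in
the hypercenter of $G$, then $h(G) \le \max(1, h(G/H))$, since the
preimage of a nilpotent subgroup of $G/H$ is nilpotent.

The induction in the next proof follows the Nonexistence Theorem of
\cite{RSS}.

\begin{theorem} \label{fitting}
  Let $D$ be a division algebra of dimension $n^2$ over its center $K$.
  Every finite quotient $A$ of $D^\times$ satisfies $h(A) \le \Omega(n) +
  2$.  In particular, $A$ is solvable.
\end{theorem}
\begin{proof}
  Choose a basis of $D$, and lift each element of $A$ to $D^\times$.  The
  structure constants and the coordinates of these lifts generate a
  subfield $K_0$ of $K$.  The $K_0$-span of the basis is a central
  division algebra of dimension $n^2$ over $K_0$, and its multiplicative
  group maps onto $A$.  So we may assume that $K$ has finite
  transcendence degree over its prime field.  Let $d(K)$ be this degree,
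  increased by one in characteristic 0.  We use induction on $d(K)$, for
  all $n$ at once.  Recall that $d(\overline{K}) < d(K)$ for the residue
  field $\overline{K}$ of any valuation on $K$.

  Put $k = \Omega(n) + 2$, and suppose that $A$ is a quotient of
  $D^\times$ of least order with $h(A) > k$.  Then $D$ is not
  commutative, so it is infinite and $k \ge 3$.  By minimality, $A$ has
  trivial center and is directly indecomposable.  By
  Corollary~\ref{one-valuation}, the kernel of $\chi : D^\times \to A$ is
  open with respect to a real-valued valuation $v$.  Let $\Oo$, $\mm$ and
  $\overline{D}$ be its valuation ring, maximal ideal and residue
  division ring.  Put
  \[ G = \chi(\Oo^\times), \qquad P = \chi(1 + \mm). \]
  Then $A/G$ is abelian, and $G/P$ is a quotient of
  $\overline{D}^\times$.

  Since $P$ is finite, there is $\gamma > 0$ such that every element of
  $P$ is $\chi(1+x)$ for some $x$ with $v(x) \ge \gamma$.  For $j \ge 1$,
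  let
  \[ \mathfrak{a}_j = \{x \in D ~|~ v(x) \ge j\gamma\}, \qquad P_j =
  \chi(1 + \mathfrak{a}_j). \]
  The groups $P_j$ are normal in $A$.  They satisfy $P_1 = P$ and
  $[P,P_j] \subseteq P_{j+1}$, and $P_j = 1$ for large $j$.  So $P$ is
  nilpotent.  If $\overline{D}$ were finite, $G/P$ would be abelian and
  $h(A) \le 3 \le k$.  Hence $\overline{D}$ is infinite.

  \begin{claim}
    The group $G$ acts trivially on each $P_j/P_{j+1}$.
  \end{claim}
  \begin{proof}
    The map $\lambda : \mathfrak{a}_j \to P_j/P_{j+1}$ sending $x$ to the
    class of $\chi(1+x)$ is a surjective homomorphism from the additive
    group.  Therefore
    \[ L = \{u \in \Oo ~|~ \lambda(ux) = \lambda(xu) \text{ for all } x
    \in \mathfrak{a}_j\} \]
    is an additive subgroup of $\Oo$.  A unit lies in $L$ exactly when it
    acts trivially on $P_j/P_{j+1}$.  So $L$ contains $H = \Oo^\times
    \cap \chi^{-1}(P)$.  This $H$ is the full preimage in $\Oo$ of a
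    normal subgroup of finite index in $\overline{D}^\times$.  By
    Corollary~\ref{recurrence} for $\overline{D}$, we have $H - H = \Oo$.
    Thus $L = \Oo$.
  \end{proof}

  So $P$ lies in the hypercenter of $G$.  Let $m^2$ be the dimension of
  $\overline{D}$ over its center.  By Fact~\ref{classical}.4, $v$ is
  non-trivial on $K$, the center of $\overline{D}$ is finite over
  $\overline{K}$, and $m$ divides $n$.  The inductive hypothesis applies
  to $\overline{D}$, and gives
  \[ h(G) \le \max(1,h(G/P)) \le \Omega(m) + 2. \]
  If $m < n$, then $h(A) \le h(G) + 1 \le k$.  If $m = n$, then
  Fact~\ref{classical}.4 gives $D^\times = K^\times \Oo^\times$.  The
  central subgroup $\chi(K^\times)$ is trivial, so $A = G$ and again
  $h(A) \le k$.  Both cases contradict the choice of $A$.
\end{proof}

\begin{remark}
  The bound is attained for $n = 2$.  If $D$ is the quaternion division
  algebra over $\mathbb{Q}_2$, then $D^\times/\mathbb{Q}_2^\times(1 +
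  \mm^2)$ is the symmetric group on four letters, of Fitting length 3.
\end{remark}

Finite dimension entered Theorems~\ref{congruence} and \ref{v-graph} only
in passing from topologies to valuations.  We have not settled the
following.

\begin{question} \label{open}
  If $D$ has infinite dimension over its center, can the V-topologies in
  Theorem~\ref{local-global} be chosen to come from valuations, with
  values in ordered groups that need not be abelian?
\end{question}

\begin{thebibliography}{99}

\bibitem{BS} V.~Bergelson and D.~B. Shapiro.  Multiplicative subgroups of
  finite index in a ring.  \emph{Proc. Amer. Math. Soc.}, 116:885--896,
  1992.

\bibitem{DHK} K.~Dupont, A.~Hasson, and S.~Kuhlmann.  Definable
  valuations induced by multiplicative subgroups and NIP fields.
  arXiv:1704.02910.

\bibitem{ERS} I.~Efrat, A.~S. Rapinchuk, and Y.~Segev.  On graphs and
  valuations.  arXiv:1401.8213.

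\bibitem{EP} A.~J. Engler and A.~Prestel.  \emph{Valued Fields}.
  Springer, 2005.

\bibitem{HJ} A.~W. Hales and R.~I. Jewett.  Regularity and positional
  games.  \emph{Trans. Amer. Math. Soc.}, 106:222--229, 1963.

\bibitem{J1} W.~Johnson.  Dp-finite fields I: infinitesimals and positive
  characteristic.  arXiv preprint, 2019.

\bibitem{J2} W.~Johnson.  Dp-finite fields II: the canonical topology and
  its relation to henselianity.  arXiv preprint, 2019.

\bibitem{Morandi} P.~Morandi.  The Henselization of a valued division
  algebra.  \emph{J. Algebra}, 122:232--243, 1989.

\bibitem{OpenAI} OpenAI.  The Margulis--Platonov conjecture over number
  fields; The Margulis--Platonov conjecture over global function fields.
  Preprints, \texttt{github.com/openai/math}, 2026.

\bibitem{PZ} A.~Prestel and M.~Ziegler.  Model theoretic methods in the
  theory of topological fields.  \emph{J. Reine Angew. Math.},
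  299/300:318--341, 1978.

\bibitem{Rap} A.~S. Rapinchuk.  The Margulis--Platonov conjecture for
  $\mathrm{SL}_{1,D}$ and 2-generation of finite simple groups.
  \emph{Math. Z.}, 252:295--313, 2006.

\bibitem{RS} A.~S. Rapinchuk and Y.~Segev.  Valuation-like maps and the
  congruence subgroup property.  \emph{Invent. Math.}, 144:571--607,
  2001.

\bibitem{RSS} A.~S. Rapinchuk, Y.~Segev, and G.~M. Seitz.  Finite
  quotients of the multiplicative group of a finite dimensional division
  algebra are solvable.  \emph{J. Amer. Math. Soc.}, 15:929--978, 2002.

\bibitem{Segev} Y.~Segev.  On finite homomorphic images of the
  multiplicative group of a division algebra.  \emph{Ann. of Math.},
  149:219--251, 1999.

\bibitem{SS} Y.~Segev and G.~M. Seitz.  Anisotropic groups of type $A_n$
  and the commuting graph of finite simple groups.  \emph{Pacific J.
  Math.}, 202:125--225, 2002.

\bibitem{TW} J.-P. Tignol and A.~R. Wadsworth.  \emph{Value Functions on
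  Simple Algebras, and Associated Graded Rings}.  Springer, 2015.

\bibitem{Turnwald} G.~Turnwald.  Multiplicative subgroups of finite index
  in a division ring.  \emph{Proc. Amer. Math. Soc.}, 120:377--381, 1994.

\end{thebibliography}

\end{document}
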